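\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\se}[1]{{\section{#1}} {\setcounter{equation}{0}}}
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{de}{Definition}[section]

\def\k{{K\"{a}hler }}
\def\ke{{K\"{a}hler-Einstein }}
\def\pf{\noindent{\bf Proof:} }
\def\done{\hfill\rule{2.1mm}{2.1mm}\medskip}
\def\Im{{\rm Im}\,}
\def\Re{{\rm Re}\,}
\def\e{\varepsilon}
\def\D{{\cal D}}
\def\cL{{\cal L}}
\def\n{{\mathfrak n}}
\def\kk{{\mathfrak k}}

\begin{document}
\title{{\bf Hamiltonian stable minimal Lagrangian submanifolds in \ke manifolds with positive first Chern class}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We prove that every compact \ke manifold with positive first Chern class and complex dimension at least three contains infinitely many closed immersed minimal Lagrangian submanifolds. They are Hamiltonian stable, and their tangent planes become equidistributed. No symmetry or degeneration of the manifold is assumed.
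\end{abstract}

\se{Introduction}
Let $(X,g,\omega)$ be a compact \ke manifold of complex dimension $n$, with ${\rm Ric}=g$. Submanifolds in this paper are closed, oriented and immersed. The Hamiltonian variations of a Lagrangian submanifold $L$ are the normal fields $J\nabla v$, where $v$ is a function on $L$.
\begin{de}
A minimal Lagrangian submanifold is Hamiltonian stable if the second variation of volume is nonnegative on Hamiltonian variations. It is Hamiltonian rigid if every Hamiltonian Jacobi field is the normal part of a Killing field of $X$.
\end{de}
\begin{prop}[Oh \cite{O}]\label{oh}
A minimal Lagrangian $L$ is Hamiltonian stable if and only if $-\Delta_L$ has no eigenvalue in $(0,1)$. Its Hamiltonian Jacobi fields are given by the eigenfunctions with eigenvalue $1$.
\end{prop}
\pf The second variation along $J\nabla v$ is $\int_L(\Delta v)^2-|\nabla v|^2$. Expand $v$ in eigenfunctions. \done

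Minimal Lagrangians are locally abundant in every \ke manifold \cite{B}. The closed ones in the literature rely on special features of $X$. They include real loci, orbits in toric manifolds and group compactifications \cite{G,P}, and homogeneous or glued examples in projective spaces \cite{O,AO,HK}. For negative first Chern class, Ruan \cite{R} found minimal Lagrangian tori near toroidal degenerations, where the metric is close to a toric model. He singled out our ignorance of \ke metrics as a basic obstacle to further constructions. Joyce, Lee and Schoen \cite{JLS} found H-minimal Lagrangian tori in all compact \k manifolds, but these tori are small and far from minimal.

To our knowledge, it has been open whether an arbitrary $X$ as above contains even one closed minimal Lagrangian. The main result answers this for $n\geq3$.\\

\noindent{\bf Theorem \ref{main}} {\it If $n\geq 3$, then $X$ contains a sequence of closed connected immersed minimal Lagrangian submanifolds $L_j$ that are Hamiltonian stable and Hamiltonian rigid. Their normalized volume measures, lifted by the tangent planes, converge to the uniform probability measure on the bundle of oriented Lagrangian planes of $X$.}\\

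The $L_j$ become dense, so they fall into infinitely many congruence classes. This appears to be new already for Hamiltonian stable minimal Lagrangians in $\mathbb{C}P^n$. We do not treat $n=2$, and we make no claim of embeddedness. Embeddedness can be very restrictive: in $\mathbb{C}P^2$ the only embedded minimal Lagrangian torus is the Clifford torus \cite{LMY}.

Two things make the positive case difficult. The linearized equation $\Delta v+v=f$ has no maximum principle, and there are no deformation parameters with which to cancel its cokernel. We build an approximate solution with very many sheets and join them by necks along expander graphs. The low spectrum of the result is then governed by the sub-Laplacian of the canonical circle bundle, which the Einstein equation controls. This gives both existence and stability.

Several ideas come from elsewhere. The approximation of positive currents by cycles is in the spirit of \cite{S,BI,DLY}, and closing up equidistributed pieces recalls \cite{KM}. The necks are Lawlor's \cite{La}. Their gluing was developed in \cite{Bu,Le,J}, and large arrays of necks occur in doubling constructions such as \cite{KY}. We also use Rumin's operator \cite{Ru}, classifying spaces of the type in \cite{Bd,RS}, and the entropy method of \cite{BDKY}.

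Section 2 contains the deformation formulas. Section 3 constructs almost minimal Lagrangians with polynomial bounds. In section 4 we insert the necks, and in section 5 we solve the equation and prove stability.

\se{Deformation of Legendrian lifts}
Let $Y$ be the unit circle bundle of $K_X$, with connection form $\alpha$, Reeb field $\xi$ and tautological $n$-form $\Omega$. Then
\[
d\alpha=\omega,\qquad d\Omega=i\alpha\wedge\Omega .
\]
We identify $\ker\alpha$ with $TX$, write $\nabla$ for the horizontal covariant derivative, and put $\Delta_b={\rm tr}\,\nabla^2$. The derivative $\xi\psi$ is a component of $\nabla^2\psi$.

On an oriented Legendrian plane, $\Omega=e^{i\theta}{\rm vol}$. We call $\theta$ the phase, and the plane special if $\theta=0$. A Legendrian submanifold projects to a Lagrangian with mean curvature $H=J\nabla\theta$, so special Legendrians project to minimal Lagrangians.

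For $\psi\in C^\infty(Y)$, the Lefschetz isomorphism gives a horizontal $(n-1)$-form $\gamma_\psi$ with $\omega\wedge\gamma_\psi=d\psi\wedge\Im\Omega$ on $\ker\alpha$. Then
\begin{equation}\label{rumin}
d(\psi\,\Im\Omega-\alpha\wedge\gamma_\psi)=\alpha\wedge\D\psi,
\end{equation}
where $\D\psi$ is the horizontal part of $(\xi\psi)\Im\Omega+\psi\,\Re\Omega+d\gamma_\psi$. It depends linearly on $\psi$ and $\nabla^2\psi$.
\begin{prop}\label{var}
Deform a Legendrian $L$ by the field $V=v\xi+J\nabla v$. The variation of $\Im\Omega|_L$ is $(Dv)\,{\rm vol}$, where
\[
Dv={\rm div}(\cos\theta\,\nabla v)+v\cos\theta .
\]
The variation of $\int_L\psi\,\Im\Omega$ is
\begin{equation}\label{two}
\int_Lv\,\D\psi=\int_L\big(\psi\,Dv+(V\psi)\sin\theta\big){\rm vol}.
\end{equation}
On a special plane $P$ we have $\D\psi(P)={\rm tr}_P\nabla^2\psi+\psi$.
\end{prop}
\pf The first formula follows from Cartan's formula and $\imath(J\nabla v)\Im\Omega|_L=\cos\theta*dv$. It gives the right side of (\ref{two}), and (\ref{rumin}) gives the left side. For the last statement, integrate (\ref{two}) by parts, taking $L$ tangent to $P$ with vanishing second fundamental form at that point. \done

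The average of $\D\psi(P)$ over the special planes at a point is therefore
\[
\cL\psi=\tfrac12\Delta_b\psi+\psi .
\]
\begin{lm}\label{spec}
Let $n\geq3$. The only eigenfunctions of $-\frac12\Delta_b$ with eigenvalue at most $1$ are the constants and the elements of $\kk=\ker\cL$, which are Killing potentials on $X$. If $\psi\in\kk$, then $\D\psi=0$, and $\int_L\psi\,\Im\Omega=0$ for every Legendrian $L$.
\end{lm}
\pf Decompose under the circle action. Functions of weight $k\neq0$ are sections of $K_X^{\mp k}$, and the Bochner-Kodaira identities give $-\Delta_b\geq n|k|>2$ on them. In weight zero, the Matsushima-Lichnerowicz theorem says that the first positive eigenvalue of $X$ is at least $2$, with equality only for Killing potentials.

For such a potential, $V=\psi\xi+J\nabla\psi$ satisfies $L_V\Omega=i(\psi+\frac12\Delta\psi)\Omega=0$. Hence
\[
\psi\,\Im\Omega-\alpha\wedge\imath(V)\Im\Omega=d\,\imath(V)\Re\Omega ,
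\]
which gives both assertions. \done

We write $\cL^{-1}$ for the inverse on $\kk^\perp$. By \cite{JS}, the kernel of $e^{t\cL}$ satisfies
\begin{equation}\label{heat}
|\nabla_y^j\nabla_z^k\,e^{t\cL}(y,z)|\leq C_{jk}\,t^{-n-1-(j+k)/2}e^{-d(y,z)^2/Ct},\qquad 0<t\leq4,
\end{equation}
where $d$ is the Carnot-Carath\'eodory distance. Note also that $\xi$ commutes with $\cL$.

\se{Almost minimal Lagrangian submanifolds}
From now on $n\geq3$. Let $Z\to Y$ be the bundle of special planes, with fibre $SU(n)/SO(n)$. It is also the bundle of oriented Lagrangian planes of $X$. Let $\mu$ be the volume of $Y$ times the invariant probability measure of the fibre, and put
\[
T(\phi)=\int_Z\phi(P)\,d\mu
\]
for $n$-forms $\phi$ on $Y$. A Legendrian with small phase defines a measure on $Z$: lift its volume by the special planes $e^{-i\theta/n}T_yL$. Fix a metric for the weak topology on measures, and a number $\e_0>0$. Below, $o(1)$ refers to $\delta\to0$.

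The trace-free part of the Levi-Civita connection splits $TZ$ into horizontal and vertical parts.
\begin{lm}\label{lift}
There is a smooth current $S$ on $Z$ such that ${\bf T}=\partial S$ satisfies $\imath(\alpha){\bf T}=0$ and equals $P\mu$ up to terms with a vertical factor.
\end{lm}
\pf The fibre average $\bar P$ of the $n$-vector $P$ is invariant and primitive, so it is a multiple of the dual of $\Re\Omega$. Thus $\bar P\mu$ is represented by a form $\Re(a\,\alpha\wedge\Omega)\wedge\nu$, where $a$ is a constant and $\nu$ is the vertical volume form. Since the curvature has type $(1,1)$, we have $\Omega\wedge d\nu=0$. So this form is $d(\Im(a\Omega)\wedge\nu)$, and $\bar P\mu=\partial S_0$.

The difference $P-\bar P$ has mean zero on each fibre. It is therefore the divergence of a vertical vector field with values in primitive $n$-vectors of $\ker\alpha$. This field defines a current $S_1$ that is killed by contraction with $\alpha$ and $\omega$. Hence $\imath(\alpha)\partial S_1=0$, and with the right sign $\partial S_1=(P-\bar P)\mu$ up to terms with a vertical factor. Take $S=S_0+S_1$. \done

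For small $\delta$ put $r=\delta^{2n+3}$, and give $Z$ the metric
\[
g_\delta=r^{-2}|\cdot|_P^2+(\delta r)^{-2}|\cdot|_{JP}^2+(\delta r^2)^{-2}\alpha^2+\delta^{-2}|\cdot|^2_{\rm vert}.
\]
To an oriented orthonormal frame $e$ of $P$ we attach a chart, measurably in $e$. Take coordinates $(x,p,u)$ on $Y$, with uniform bounds, such that $\alpha=du-p\cdot dx$, and $\partial_x=e$, $\partial_p=Je$ at the origin. Record a special plane by the trace-free part $q$ of its slope. Then divide $x,p,u,q$ by $r,\delta r,\delta r^2,\delta$.

Before rescaling, two charts at bounded $g_\delta$-distance differ on $X$ by quadratic terms and an affine unitary map whose linear part is within $O(\delta)$ of $SO(n)$. So as $\delta\to0$ the following hold, uniformly on bounded sets.
\begin{itemize}
\item $g_\delta$ converges smoothly to $|dx|^2+|dp-q\,dx|^2+(du-p\cdot dx)^2+|dq|^2$.
\item The transition maps converge smoothly to the transitive group of isometries generated by Euclidean motions of $x$ and by adding $2$-jets of harmonic polynomials of degree at most two.
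\item For a suitable constant $V_\delta$, the current $V_\delta{\bf T}$ converges to the unit $n$-vector tangent to the $2$-jet graphs of these polynomials, times the volume.
\end{itemize}
For the last point, $\bf T$ has no Reeb factor, and its terms with a vertical factor have relative size $O(r\delta^{-n})$.

A simplex will mean an oriented tuple of points of $Z$. The size of a chain is the largest $g_\delta$-diameter of its simplices. Its density is the supremum, over unit balls, of the total absolute coefficient of the simplices with a vertex in the ball. Take a maximal $\kappa_0$-separated net, with $\kappa_0$ a small constant. Let $\zeta_v$ be a partition of unity with bounded derivatives, subordinate to the balls of radius $2\kappa_0$ about the net points. The Whitney map
\[
W(S)=\sum S(\zeta_{v_0}d\zeta_{v_1}\wedge\cdots\wedge d\zeta_{v_k})\,(v_0,\ldots,v_k)
\]
is a chain map from currents to chains.
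\begin{lm}\label{cycle}
There are constants $C$ and $M$, depending on $\e_0$, such that for small $\delta$ there is an integral $n$-cycle $c$ of size and density at most $C$ with these properties.
\begin{enumerate}
\item Its coefficients are positive. In the chart of a vertex, each simplex has a positively oriented $x$-projection of volume at least $1/C$.
\item Every ball of radius $C$ contains a simplex of $c$.
\item $c-MV_\delta W({\bf T})$ bounds a chain of size and density at most $C$.
\item The simplices, weighted by coefficient and $x$-volume, are distributed within $\e_0$ of $\mu$ after normalization.
\end{enumerate}
\end{lm}
\pf Let $R$ be a large integer. In this proof $C$ does not depend on $R$ or $M$. Let $Q_e$ be the cube $x\in[0,R]^n$, $p=u=q=0$ in the chart $e$, with the standard triangulation into simplices of unit size. Move its vertices to nearest net points to get a chain $Q'_e$. Coning face by face gives a chain homotopy $h$, bounded on each face, with
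\[
W(Q_e)-Q_e'=\partial h(Q_e)+h(\partial Q_e).
\]
Let ${\sf E}$ be $R^{-n}$ times the integral over frames, for the $g_\delta$-volume and Haar probability measure. In the limit model, ${\sf E}Q_e$ equals the limit of $V_\delta{\bf T}$. So for $B=V_\delta W(S)-{\sf E}h(Q_e)$, the chain
\[
\partial B-{\sf E}Q'_e={\sf E}h(\partial Q_e)+W(V_\delta{\bf T}-{\sf E}Q_e)
\]
has density at most $C/R+o(1)$. Write ${\sf E}Q'_e=\sum w_QQ$, summed over the possible values of $Q'_e$. At most $C(R)$ of these meet any unit ball. Round down the coefficients of $MB$. If $M$ is large given $R$, we obtain an integral cycle
\[
\partial\lfloor MB\rfloor=\sum\lfloor Mw_Q\rfloor Q+c',
\]
where $c'$ has size at most $C$ and density at most $CM/R$.

Next we put $c'$ in general position by a chain map $\Gamma$. It fixes vertices and all faces of the chains $Q$. For any other simplex $\sigma$, let $\Gamma\sigma$ be the cone over $\Gamma\partial\sigma$ from a nearby point. Choose that point with $x$-coordinate at distance at least $1/C$ from the affine spans of the boundedly many simplices of $\Gamma\partial\sigma$. Then $\Gamma c'$ has density at most $CM/R$. Its simplices have size at most $C$ and $x$-volume at least $1/C$, where these two constants do not depend on $\kappa_0$. They may have either orientation.

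It remains to cancel the negative simplices. Divide the cubes into subcubes of a fixed large side $R_1$, taking $R$ to be a multiple of $R_1$. Every ball of radius $\frac12$ contains at least $M/C$ centres of subcubes, counted with multiplicity. For large $R$ we can therefore give each negative simplex $\sigma$, with multiplicity, its own subcube with centre near $\sigma$. The $x$-projection of $\sigma$ lies inside this subcube.

The subcube has a triangulation that contains this projection and is unchanged on the boundary. To see this, give the vertices of $\sigma$ height $0$. Give the boundary vertices height $1$ plus a small multiple of a convex function inducing the standard triangulation. Take the lower convex hull and refine it without new vertices.

Positivity of a triangulation is an open condition, and the possible $\sigma$ form a compact set. So finitely many such triangulations suffice, with a uniform lower bound on volumes, and they stay positive after the vertices are moved if $\kappa_0$ is small. Substituting them cancels all negative simplices and gives $c$.

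All changes were boundaries of local chains of bounded density, which gives 3. They affect a fraction $O(1/R)$ of the simplices, which gives 2 and 4 for large $R$. \done

To desingularize $c$ we need a fact about branched covers. A {\it simple cover} is a proper smooth map between manifolds of equal dimension that is a local diffeomorphism outside a submanifold of codimension two, near which it has the form $(t,w)\mapsto(t,w^2)$. As part of the structure, the normal coordinate $w$ is specified to first order up to complex conjugation.
\begin{lm}\label{cover}
For $k\geq2$ and $d\geq1$ there is $m\geq1$ with the following property. For any simple cover of degree $d$ of a neighborhood of $D^{n-k}\times S^{k-1}$, the disjoint union of $m$ copies extends to a simple cover of $D^{n-k}\times D^k$.
\end{lm}
\pf Let $d\geq2$, the other case being trivial. A small deformation, which can be absorbed in a collar, makes the branch locus self-transverse in the base. Near a point with $j$ branch points above it, the cover is then a model over $\mathbb{C}^j$. The structure group of the model is $H_j=(\mathbb{Z}_2\wr\Sigma_j)\times\Sigma_{d-2j}$, acting on $\mathbb{C}^j$ by conjugations and permutations.

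We use the Pontryagin-Thom construction, as in \cite{Bd,RS}. Start with $B\Sigma_d$. For $j=1,2,\ldots$, attach the disc bundle of $EH_j\times_{H_j}\mathbb{C}^j$ by the map classifying the model cover over its sphere bundle. Call the result $B_d$. Simple covers in general position are induced by maps to $B_d$ transverse to the zero sections. Extending such a map extends the cover.

The first attachment kills the transpositions, so $B_d$ is simply connected. Every attached bundle is nonorientable over the classifying space of a finite group, so its Thom space is rationally acyclic. Thus $B_d$ is rationally acyclic, and its homotopy groups are finite by Serre's theorem. Let $m$ be the order of $\pi_{k-1}(B_d)$.

Deform the $m$ copies separately, so that they are trivial outside disjoint balls of $S^{k-1}$. The class of their union in $\pi_{k-1}(B_{md})$ is then the sum of the images of the original class under $m$ stabilization maps. These maps differ by permutations of sheets, so they induce the same homomorphism. The sum vanishes. \done

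\begin{prop}\label{approx}
There are constants $A$ and $C$ such that for small $\delta$ there are a Legendrian $L_0$ and a number $V\geq1$ with these properties.
\begin{enumerate}
\item $|\theta|\leq C\delta$ and ${\rm vol}(L_0)\leq\delta^{-A}$, and $L_0$ has bounded geometry at scale $\delta^A$.
\item $|V^{-1}\int_{L_0}\phi-T(\phi)|\leq Cr\|\phi\|_{C^1}$.
\item The measure of $L_0$ on $Z$, divided by $V$, is within $\e_0+o(1)$ of $\mu$. It is comparable to $\mu$ on products of a ball of radius at least $\delta^2$ in $Y$ with a ball of radius at least $\delta^{1/n^2}$ in the fibre.
\end{enumerate}
\end{prop}
\pf For each $k$-dimensional face $\sigma$ of $c$ we construct a smooth simplex $|\sigma|\subset Y$ and an $n$-dimensional Legendrian piece $N_\sigma\supset|\sigma|$. In the chart of a vertex we require three things.
\begin{itemize}
\item The $x$-projection of $|\sigma|$ is $o(1)$-close to affine, compatibly with faces.
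\item $N_\sigma$ is the $1$-jet graph of a function with bounded derivatives over the $c_k$-neighborhood of this projection.
\item $N_\sigma=N_\tau$ over the $c_k$-neighborhood of each face $\tau$.
\end{itemize}
For a vertex take $p=u=0$. For the inductive step choose $c_k\ll c_{k-1}$. As the simplices are uniformly nondegenerate, the functions of the faces then agree wherever their $3c_k$-neighborhoods meet. Extend them by a cutoff, and extend the parametrization from the boundary. In the unscaled metric the tangent planes of $N_\sigma$ are within $C\delta$ of the planes of the vertices.

Take as many copies of each $n$-simplex as its coefficient, and glue their codimension one faces in pairs with opposite orientations. Paired simplices lie on opposite sides of their face $\tau$ in $N_\tau$. So we get a smooth Legendrian away from the faces of codimension two. Near any face $\sigma$, the copies containing $\sigma$ form a branched cover of $N_\sigma$ of bounded degree.

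Choose radii $\varrho_2\ll\cdots\ll\varrho_n\ll c_n$. For $k=2,\ldots,n$ in turn, treat all faces $\sigma$ of codimension $k$ as follows. Remove from $\sigma$ a collar of width intermediate between $\varrho_k$ and $\varrho_{k+1}$, or nothing if $k=n$. Let $D^{n-k}\times D^k\subset N_\sigma$ be the tube of radius $\varrho_k$ about the rest. By the earlier steps, the part belonging to $\sigma$ is a simple cover near $D^{n-k}\times S^{k-1}$. Replace the whole object by a bounded number of copies, and refill each tube by lemma \ref{cover}.

At each step the boundary covers form a precompact family. A filling of one of them serves for all nearby ones after a small change in a collar. Hence finitely many fillings suffice, and all bounds are uniform in the rescaled charts.

We now have a closed manifold mapping to $Y$. It is a Legendrian immersion except along a submanifold of codimension two, near which it is a double branched cover of an immersed Legendrian piece $N$. Let $z=w^2$ be the normal coordinate on $N$ given by the exponential map, with real axis determined by the structure of the cover. In a standard neighborhood of $N$, replace the double cover by the $1$-jet graph of
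\[
\delta r^2\,\zeta(|z|/r)\,\Re(z/r)^{3/2},
\]
where $\zeta$ is a fixed cutoff, equal to $1$ near $0$ and with small support. This function is invariant under conjugation of $w$. Its differential is linear in $w$ near $w=0$, so the graph is a smooth immersion, with bounded geometry at scale $\delta^2r$.

The Hessian of this function is a trace-free matrix of rank two, plus $O(\delta)$. The graph of such a matrix has phase zero. So the resulting Legendrian $L_0$ satisfies 1. Outside a portion of relative volume $O(\delta^2)$, its tangent planes are within $C\delta^{1/2}$ of the planes of the vertices. With $V$ equal to $MV_\delta$ times the number of copies, 3 follows from lemma \ref{cycle}.

For 2, embed $Y$ in a Euclidean space, extend $\phi$, and realize simplices affinely. They have diameter $O(r)$. By part 3 of lemma \ref{cycle} and Stokes' formula, $V^{-1}\int_{L_0}\phi$ differs from $W({\bf T})(\phi)$ by $O(r)\|\phi\|_{C^1}$. Up to the same error, the latter is ${\bf T}(\Theta^*\phi)$, where $\Theta=\sum\zeta_vv$. The map $\Theta$ is within $O(r)$ of the projection to $Y$ and is $Cr$-Lipschitz for $g_\delta$. Since $\bf T$ is closed and projects to $T$, the homotopy formula finishes the proof. \done

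We now set
\[
\ell=\delta^{A+1},\qquad b=\log(1/\delta),\qquad \e=b^{-1000},\qquad w=\e^{10n}.
\]
A quantity is {\it negligible} if it is bounded by a positive power of $\delta$, and hence by every power of $\e$. Unless stated otherwise we use on $Y$ the metric $\ell^{-2}g+\ell^{-4}\alpha^2$, and rescale $\alpha$ and $\Omega$ accordingly. The zeroth order terms of $D$, $\D$ and $\cL$ then acquire a factor $\ell^2$. Bounded regions of $Y$ differ negligibly from the Heisenberg group $\mathbb{H}=\mathbb{C}^n\times\mathbb{R}$. Let ${\cal P}$ be the manifold of special affine Legendrian planes in $\mathbb{H}$. Put
\[
\langle\phi\rangle=\int_Y\|\phi\|_{C^1(B(y,1))}\,dy,\qquad [\psi]=\langle\D\psi\rangle .
\]
Other fixed radii give equivalent norms. The {\it cells} of a Legendrian are the intrinsic unit balls about the points of a maximal $1$-separated subset.
\begin{prop}\label{sheets}
There are a Legendrian $L'$ with volume at most $\delta^{-C}$ and a number $\n\geq1/\delta$ with these properties.
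\begin{enumerate}
\item Every intrinsic ball of radius $\e^{-n}$ differs negligibly, in each $C^k$ norm, from a ball in a plane of $\cal P$. In particular each cell has an approximating plane.
\item Fix $R_0$. In a chart at any $y\in Y$, take a ball of radius $w$ in $\cal P$ whose planes pass within $R_0$ of $y$. The number of cells within $R_0+2$ of $y$ whose planes lie in this ball is comparable to $\n w^{\dim\cal P}$.
\item For some $c>0$,
\[
\Big|\n^{-1}\!\int_{L'}\phi-T(\phi)\Big|\leq\delta^c\langle\phi\rangle,\qquad
\Big|\n^{-1}\!\int_{L'}\psi\,\Im\Omega\Big|\leq\delta^c[\psi].
\]
\item After normalization, the measure of $L'$ on $Z$ is within $\e_0+o(1)$ of $\mu$.
\end{enumerate}
\end{prop}
\pf In this proof we use the unscaled metric. Choose finitely many contact vector fields spanning $TY$. Let $\varphi_s$ be the time-one flow of their linear combination with coefficients $s$. Choose $s$ at random, with a smooth bump density of width $\delta$.

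Averaging over $s$ is a smoothing at scale $\delta$, whose kernel has $C^1$ norm $O(\delta^{-2n-2})$. By proposition \ref{approx}, the mean of $V^{-1}\varphi_s(L_0)$ is a smooth current $T'=T+O(\delta)$. Moreover, for each fibre ball of radius at least $2\delta^{1/n^2}$, the mean measure has a density on $Y$ comparable to that of $\mu$.

Put $\eta=\delta^{1/2}$. Consider the functions $\chi$ that satisfy $|\nabla^j\chi|\leq C_j\eta s^{2-j}$ for all $j$ and some $s\in[\ell,1]$, where the $C_j$ are suitable constants. Let $G_\chi$ be the time-one contact flow of $\chi$. Follow a trajectory with a moving chart at scale $\ell$. The part of $\chi$ of degree at most one only moves the chart, and the rest is $O(\eta)$ in each $C^k$ norm. So $G_\chi\varphi_s(L_0)$ satisfies 1, and the density bounds persist.

Let $m_\chi$ be the density on $Y$ of $\Im\Omega$ evaluated on $(G_\chi)_*T'$. Along a trajectory $\nabla^2\chi$ varies by $O(\eta^2)$. So proposition \ref{var} gives, pointwise,
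\[
m_\chi=\cL\chi+O(\delta).
\]
By lemma \ref{spec}, $m_\chi$ is orthogonal to $\kk$.

We claim that for each $\psi\perp\kk$ some $\chi$ satisfies
\begin{equation}\label{sep}
\int m_\chi\psi\leq C\delta\ell^2\|\cL\psi\|_{L^1}.
\end{equation}
Decompose $\psi$ dyadically by the heat semigroup:
\[
\psi=(\psi-e^{\ell^2\cL}\psi)+\sum_jA_j\cL\psi .
\]
There are $O(b)$ operators $A_j$. One is $\cL^{-1}e^{\cL}$. The others have the form $-\int_{s_j^2}^{s_{j+1}^2}e^{t\cL}dt$ with $s_{j+1}\leq2s_j$. All are self-adjoint, and by (\ref{heat}) they satisfy $|\nabla^iA_jh|\leq C_is_j^{2-i}\sup|h|$, with $s_j=1$ for the first.

Choose $j$ for which $a=\|A_j\cL\psi\|_{L^1}$ is largest, and take $\chi=-\eta A_j\,{\rm sign}(A_j\cL\psi)$. Then
\[
\int m_\chi\psi\leq-\eta a+C\delta\big(ba+\ell^2\|\cL\psi\|_{L^1}\big),
\]
which proves (\ref{sep}).

By (\ref{heat}) and the fact that $\xi$ commutes with $\cL$, we have $\|\psi\|_{C^1}\leq\ell^{-C}[\psi]$ on $\kk^\perp$. So the unit ball of $[\,\cdot\,]$ in $\kk^\perp$ is precompact in $L^1$. The minimax theorem now gives a finite convex combination of the $m_\chi$ that satisfies the second estimate in 3. Choose $\chi$ at random with these weights, independently of $s$. The mean of $V^{-1}G_\chi\varphi_s(L_0)$ then satisfies 3 and 4.

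Let $L'$ be the disjoint union of $N$ independent samples, and $\n=NV\ell^{n+2}$. Partition the bundle of oriented Legendrian planes into polynomially many sets, of diameter a high power of $\delta$. If $N$ is a sufficiently large power of $1/\delta$, Chebyshev's inequality gives a sample whose mass on each set agrees with the mean up to any prescribed power of $\delta$. This gives 3 and 4. By 1, the density bounds translate into the count in 2. \done

\se{Networks of Lawlor necks}
For $A,B\in\cal P$, write $A\to B$ if their projections to $\mathbb{C}^n$ are transverse and the characteristic angles from $A$ to $B$, taken in $(0,\pi)$, have sum $\pi$. This is an open condition. The projections then cross at one point, and ${\rm gap}(A,B)$ denotes the height of $B$ over $A$ there.

For such a pair, Lawlor's neck (\cite{La}, \cite[Example 6.11]{J}) is a special Lagrangian $S^{n-1}\times\mathbb{R}$, depending smoothly on the pair. By its explicit formula we may scale it so that the ends of its Legendrian lift are the $1$-jet graphs, over the two planes, of
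\[
-|x|^{2-n}+O(|x|^{-n})\quad\hbox{and}\quad a+|x|^{2-n}+O(|x|^{-n}).
\]
The error terms can be differentiated, and $a=a(A,B)$ is smooth. So a neck of size $\e$ fits a gap $\e^2a$.
\begin{lm}\label{chain}
Any two planes of $\cal P$ are the ends of a chain $B_0\to\cdots\to B_k$, with $k\geq4$, whose gaps vanish and whose crossing points are distinct. For any subchain with at least two steps, the gaps have independent differentials as functions of its interior planes.
\end{lm}
\pf A nonempty open subset of $SU(n)$ generates it as a semigroup. So any two planes through a point of $\mathbb{H}$ are joined by a chain through that point. Any two points are joined by a broken horizontal line, and each segment lies in a plane of $\cal P$. This gives a chain with zero gaps. By a detour we may assume that $k\geq4$ and that the crossing points $x_1,\ldots,x_k$ are not all equal.

Adding an affine function $h$ to the potential of $B_j$ changes the two adjacent gaps, to first order, by $h(x_j)$ and $-h(x_{j+1})$. This proves the last statement. It also shows that the sum of the gaps is a submersion on the space of translations of the interior planes in $\mathbb{C}^n$. In that space each equation $x_i=x_j$ has codimension at least $n$. So we can separate the crossing points while keeping the sum zero, and then adjust the heights. \done

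Choose a maximal $1$-separated set $\{y_i\}$ in $Y$. Let $\zeta_i$ be a partition of unity with bounded derivatives, supported in $B(y_i,2)$ and bounded below on $B(y_i,1)$. The {\it cells at $y_i$} are those with centre in $B(y_i,5)$. A {\it link} is a crossing of the sheets through two nearby cells whose planes satisfy $A\to B$ and
\[
|{\rm gap}(A,B)-\e^2a(A,B)|\leq Cw .
\]
It determines an initial and a terminal point of $L'$.
\begin{lm}\label{net}
There are a constant $\kappa>0$ and a set of links, with angles in a fixed compact set, such that the following hold.
\begin{enumerate}
\item The points of the links are $10\kappa$-separated in $L'$.
\item The initial points can be paired with the terminal points at bounded intrinsic distance.
\item The cells at each $y_i$ are the vertices of a graph with bounded degree and spectral gap bounded below. Each edge is realized by its own chain of boundedly many links, at bounded distance from $y_i$.
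\end{enumerate}
\end{lm}
\pf For each $i$ choose an expander graph on the cells at $y_i$ \cite{HLW}. We realize every edge by two chains of links, one in each direction. This gives 2 and 3.

By lemma \ref{chain} and compactness, finitely many open sets of chains suffice for all pairs of end cells, and their crossing points are uniformly separated. For each directed edge, choose uniformly and independently a chain of links in the appropriate open set. By proposition \ref{sheets}, the number of choices with $k$ steps is comparable to $\n^{k-1}w^k$.

Fix a link and a position $j$. We count the chains, over all edges, that contain the link in position $j$. One side of the link has at least two steps, say the side after it. There are at most $C(w\n)^{j-1}$ choices for the part before the link, including the first cell. The first cell leaves boundedly many choices for the last. There are then at most $Cw^{k-j}\n^{k-j-1}$ choices for the rest. So the expected number of uses of any link is at most $C/(w\n)$.

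At most $C\kappa^nw\n$ links have a point within $10\kappa$ of a given point of $L'$. Say that two chains conflict if they have points this close. The expected number of chosen chains conflicting with any given chain is at most $C\kappa^n$, which is below $1/8$ for small $\kappa$.

Take the pairs of conflicting choices as bad events. The events depending on any one of them have total probability at most $1/4$. By the asymmetric Lov\'asz local lemma \cite{AS}, some choice has no conflict. This gives 1. \done

Let $\zeta$ be a cutoff equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $d_p$ be the distance in $L'$ from a point $p$ of a link, and put
\[
U=\sum_p\mp\,\e^n\zeta(\e^{1/10}d_p)\,d_p^{2-n},
\]
with the minus sign for initial points. Away from the links, replace $L'$ by the $1$-jet graph of $U$. Near a link, take a contact chart, negligibly far from flat, in which the two sheets are planes. Insert the Lawlor neck of size $\e$, and interpolate the potentials on $\e^{1/2}\leq d_p\leq2\e^{1/2}$. Call the resulting Legendrian $\hat L$.

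Let $\rho$ be $(\e^2+|x|^2)^{1/2}$ near a neck, where $x\in\mathbb{C}^n$ is measured from the crossing, and let $\rho$ be comparable to $1$ elsewhere. Then $\hat L$ has bounded geometry at scale $\rho$. For $\rho\gg\e$ it is within $O((\e/\rho)^n)$ of a special plane at that scale. Write $|f|_*$ for the supremum plus $\rho^{1/2}$ times the $C^{1/2}$ seminorm, on a ball of radius a small multiple of $\rho$. With $\beta=1/100$, define
\begin{gather*}
\|f\|=\sup\rho^{n-\beta}|f|_*,\qquad
\|v\|_0=\sup\big(|v|_*+\rho|\nabla v|_*+\rho^2|\nabla^2v|_*\big),\\
\|v\|_2=\e^{n-2}\|v\|_0+\sup\rho^n|\nabla^2v|_* .
\end{gather*}
Put $\Lambda^2=\e^{2-n}$. Let $H_i$ and $H_i^+$ be the preimages in $\hat L$ of $B(y_i,3)$ and of a larger ball of fixed radius. Their volumes are comparable to $\n$.
\begin{lm}\label{glue}
We have $\|\theta\|+\|\rho\nabla\theta\|\leq C\e^{n+1/10}$, and
\begin{equation}\label{cur}
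\Big|\n^{-1}\!\int_{\hat L}\phi-T(\phi)\Big|\leq\e^{n-1}\langle\phi\rangle,\qquad
\Big|\n^{-1}\!\int_{\hat L}\psi\,\Im\Omega\Big|\leq\e^{n-1/2}[\psi].
\end{equation}
If $v_i$ is the mean of $v$ over $H_i$, then
\begin{equation}\label{poi}
\int_{H_i}(v-v_i)^2\leq C\Lambda^2\int_{H_i^+}|\nabla v|^2 .
\end{equation}
\end{lm}
\pf Sum the terms of $U$ in the pairs of lemma \ref{net}. Each pair gains one inverse power of the distance. Hence $\Delta U=O(\e^{n+1/10})$ away from the links. Near $p$, the remaining terms and their derivatives are $O(\e^{n-1/10})$.

On an interpolation annulus the two potentials thus differ by $O(\e^{n-1/10}+\e^{n+2}\rho^{-n})$. This contributes $O(\e^{n+1/3})$ to $\|\theta\|$. The nonlinear terms are $O(\e^{2n}\rho^{-2n})$ on $\rho\geq\e^{1/2}$, which contributes less. On the necks the phase is negligible. Derivatives are estimated in the same way.

Join the graphs to $L'$ by segments and cone off the cores of the necks. This gives a chain with boundary $\hat L-L'$ and volume $O(\e^{n-1/10})$ per cell. Stokes' formula, (\ref{rumin}) and proposition \ref{sheets} give (\ref{cur}).

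For (\ref{poi}), first extend $v$ across the removed cores, with comparable energy, and use the Poincar\'e inequality on cells. Summing over dyadic annuli in a neck shows that the means of $v$ on its two $\kappa$-balls have squared difference at most $C\e^{2-n}$ times the energy there. The same bound then holds for the two cells at the ends of an edge, with the energy along its chain. The regions involved have bounded overlap, because the points of the links are separated. Now apply the spectral gap of the graph. The cores are controlled by the Poincar\'e inequality at scale $\e$. \done

\begin{lm}\label{local}
On $\hat L$ the following hold.
\begin{enumerate}
\item If $(\Delta-1)v=f$, then $|v|_*+\rho|\nabla v|_*+\rho^2|\nabla^2v|_*\leq C\rho^{2-n+\beta}\|f\|$.
\item For every $v$, $\|v\|_2\leq C|\log\e|\,(\e^{n-2}\sup|v|+\|\Delta v\|)$.
\end{enumerate}
\end{lm}
\pf Put $\gamma=n-2-\beta$. On a minimal $n$-dimensional submanifold of $\mathbb{C}^n$,
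\[
\Delta(\e^2+|x|^2)^{-\gamma/2}\leq-\gamma\beta\,(\e^2+|x|^2)^{-\gamma/2-1}.
\]
On $\hat L$ we have $\rho|H|\leq C\e^{1/10}$, so this persists with half the constant. Cut these functions off at radius $\kappa$, and add a large constant. The result is a barrier comparable to $\rho^{-\gamma}$. The maximum principle and Schauder estimates give 1.

For 2, let $E=\e^{n-2}\sup|v|+\|\Delta v\|$. Schauder estimates give $\|v\|_0\leq C\Lambda^2E$. This bounds the Hessian where $\rho$ is comparable to $\e$. Elsewhere, cut $v$ off at the cores and regard it as a function on a flat ball of radius $\Lambda$. Its flat Laplacian is bounded in $|\cdot|_*$ by
\[
CE(\rho^{\beta-n}+\e^2\rho^{-n-2})
\]
and is supported in $\rho\geq\e$. So it has mass at most $CE$ on each unit ball. Its Newtonian potential is therefore $O(E\Lambda^2)$, with Hessian $O(E(\rho^{-n}+\log\Lambda))$. The harmonic remainder is $O(E\Lambda^2)$, so its Hessian near the centre is $O(E)$. \done

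The next estimate replaces the maximum principle.
\begin{lm}\label{ent}
Let $f=\sum f_i$, where $f_i$ is supported in $H_i$, $|f_i|\leq1$ and $\int f_i=0$. For $t_1\geq1$ and $x\in\hat L$,
\[
\int_0^{t_1}|e^{t\Delta}f(x)|\,dt\leq C\Lambda\sqrt{b\,t_1}.
\]
\end{lm}
\pf Let $p=p_t(x,\cdot)$ be the heat kernel of $\hat L$, and $a_i$ the mean of $\sqrt p$ on $H_i$. By (\ref{poi}),
\[
\Big|\int f_ip\Big|\leq\int_{H_i}|p-a_i^2|\leq C\Lambda\Big(\int_{H_i^+}|\nabla\sqrt p|^2\Big)^{1/2}\Big(\int_{H_i}p\Big)^{1/2}.
\]
Summing over $i$ gives $|e^{t\Delta}f(x)|\leq C\Lambda I(t)^{1/2}$, where
\[
I(t)=\int\frac{|\nabla p|^2}{p}=-\frac d{dt}\int p\log p .
\]
At time $\e^2$ we have $p\leq C\e^{-n}$, and always $\int p\log p\geq-\log{\rm vol}(\hat L)\geq-Cb$. Thus $\int_{\e^2}^\infty I\,dt\leq Cb$. Apply the Cauchy-Schwarz inequality for $t\geq\e^2$, and the bound $|f|\leq C$ for $t\leq\e^2$. \done

\se{Minimal Lagrangians in \ke manifolds}
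Apply Moser's construction to the normal exponential map of the projection of $\hat L$, and lift it to $Y$. This gives a strict contact immersion of a neighborhood of the zero section of $J^1\hat L$. It has uniform bounds at scale $\rho$, and for $\rho\gg\e$ it differs from the flat one by $O((\e/\rho)^n)$ at that scale. Let $L_u$ be the image of the $1$-jet graph of $u$. Define a function $F(u)$ on $\hat L$ and a measure $m(u)$ on $Y$ by
\[
\Im\Omega|_{L_u}=F(u)\,{\rm vol}_{\hat L},\qquad m(u)(\psi)=\n^{-1}\!\int_{L_u}\psi\,\Im\Omega .
\]
We want $F(u)=0$. We carry $m(u)$ along because it records the cancellation at large scales.

Put $t_1=\e^{-\beta}\Lambda^2$. For a pair $y=(f,m)$ of a function and a measure, let $\|m\|_-$ be the best constant in $|m(\psi)|\leq\|m\|_-[\psi]$, and set
\[
\|y\|=\|f\|+t_1^{-1}\|m\|_- .
\]
If this is finite, then $m$ annihilates $\kk$. Write $m_f(\psi)=\n^{-1}\int_{\hat L}\psi f$. Call $y$ {\it compatible} if
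\[
|m(\psi)-m_f(\psi)|\leq\e^{1/2}\|y\|\langle\psi\rangle\quad\hbox{for all }\psi .
\]
Let $\Phi(u)=(F(u),m(u))$. By proposition \ref{var}, its linearization at $0$ is $\Phi'v=(Dv,m'v)$, where $m'v(\psi)=\n^{-1}\int_{\hat L}v\,\D\psi$.
\begin{lm}\label{nonlin}
We have $\|\Phi(0)\|\leq C\e^{n+1/10}$. If $\|u\|_2,\|v\|_2\leq\e^n$, then $\Phi(u)$ is compatible and
\[
\|\Phi(u+v)-\Phi(u)-\Phi'v\|\leq C\e^{-n-\beta}(\|u\|_2+\|v\|_2)\|v\|_2 .
\]
\end{lm}
\pf The first estimate is lemma \ref{glue}. Points of $\hat L$ move by $O(\|u\|_0/\e)=O(\e)$, which gives compatibility.

In flat space the phase of a graph depends only on the Hessian. So the remainder for $F$ is bounded in $|\cdot|_*$ by
\[
C(|\nabla^2u|_*+|\nabla^2v|_*)|\nabla^2v|_*+C(\e/\rho)^n\rho^{-4}(\|u\|_0+\|v\|_0)\|v\|_0 .
\]
Both terms satisfy the stated bound after multiplication by $\rho^{n-\beta}$.

By (\ref{two}), the remainder for $m$ is
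\[
\n^{-1}\int_0^1\!\!\int v\,\big(\D\psi|_{L_{u+tv}}-\D\psi|_{\hat L}\big)\,dt .
\]
Positions and tangent planes move by $O(\rho^{-2}(\|u\|_0+\|v\|_0))$, and $\rho^{-2}$ has bounded integral on each cell. So this is at most $C(\|u\|_0+\|v\|_0)\|v\|_0[\psi]$, which suffices. \done

\begin{prop}\label{inv}
For small $\delta$ and every compatible $y$, there is $v$ with
\[
\|v\|_2\leq\e^{-2\beta}\|y\|,\qquad \|y-\Phi'v\|\leq\tfrac14\|y\| .
\]
\end{prop}
\pf Assume $\|y\|=1$. We will fix a small constant $\tau$, and then let $\delta\to0$. Constants $C$ are independent of $\tau$, and constants $C_\tau$ may depend on it.

All functions $v$ constructed below satisfy $\|v\|_0\leq\e^{2-n-2\beta}$. For these, the bound on $\theta$ in lemma \ref{glue} and formula (\ref{two}) give
\begin{equation}\label{small}
\|(D-\Delta)v\|=o(1),\qquad |m'v(\psi)-m_{Dv}(\psi)|\leq\e\langle\psi\rangle .
\end{equation}

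{\it Step 1: the necks.} Solve $(\Delta-1)v_1=f$. Then $f-\Delta v_1=-v_1$. Cut this function off at $\rho\approx\tau$. By lemma \ref{local}, the inner part has norm $\|\cdot\|$ at most $C\tau^2$, and the outer part has $|\cdot|_*\leq C_\tau$. The measure $m_1=m-m'v_1$ satisfies
\[
\|m_1\|_-\leq Ct_1,\qquad |m_1(\psi)|\leq C\langle\psi\rangle,
\]
the second by compatibility and (\ref{small}).

{\it Step 2: the ambient modes.} Put $\chi=\cL^{-1}e^{\tau^2\cL}m_1$ and $v_2=\chi|_{\hat L}$. On $\kk^\perp$,
\[
\cL^{-1}e^{\tau^2\cL}=-\int_{\tau^2}^{\ell^{-2}}e^{t\cL}dt+\cL^{-1}e^{\ell^{-2}\cL}.
\]
By (\ref{heat}), rescaled, applying $\D$ or two horizontal derivatives to the kernel of $e^{t\cL}$ costs a factor $1/t$. The integral of $1/t$ over this range is $O(b)$. So the two bounds on $m_1$ give, respectively,
\[
\|\chi\|_{C^3}\leq C_\tau b\,t_1,\qquad |\nabla^2\chi|+|\nabla^3\chi|\leq C_\tau b .
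\]
We have $\Delta v_2={\rm tr}_{T\hat L}\nabla^2\chi+\langle H,\nabla\chi\rangle$. The last term has norm at most $C_\tau\e^{n-9/10}bt_1=o(1)$. Therefore
\[
f-D(v_1+v_2)=f_2+f_3,\qquad |f_2|_*\leq C_\tau b,\qquad \|f_3\|\leq C\tau^2+o(1).
\]
Let $m_2=m_1-m'v_2$. Since $T(\chi\D\psi)=\int\chi\cL\psi=m_1(e^{\tau^2\cL}\psi)$, estimate (\ref{cur}) gives
\[
m_2(\psi)=m_1(\psi-e^{\tau^2\cL}\psi)+O(\e^{n-1}\|\chi\|_{C^1}[\psi]).
\]
Write $\psi-e^{\tau^2\cL}\psi=-\int_0^{\tau^2}e^{t\cL}\cL\psi\,dt$. Then (\ref{heat}) gives $\langle\psi-e^{\tau^2\cL}\psi\rangle\leq C\tau[\psi]$. Also $\e^{n-1}bt_1\to0$. Hence $\|m_2\|_-\leq C\tau+o(1)$.

Apply this with $\psi=\zeta_i$, and use compatibility and (\ref{small}). It follows that the weighted means
\[
a_i=\int_{\hat L}\zeta_if_2\Big/\int_{\hat L}\zeta_i
\]
satisfy $|a_i|\leq C\tau+o(1)$.

{\it Step 3: mixing.} Put $f_4=\sum\zeta_i(f_2-a_i)$. Then $\|f_2-f_4\|\leq C\tau+o(1)$, and lemma \ref{ent} applies to $f_4/C_\tau b$. Define
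\[
v_3=-\int_0^{t_1}\Big(1-\frac t{t_1}\Big)e^{t\Delta}f_4\,dt,\qquad
f_5=\frac1{t_1}\int_0^{t_1}e^{t\Delta}f_4\,dt .
\]
Then $\Delta v_3=f_4-f_5$, and
\[
\sup|f_5|+t_1^{-1}\sup|v_3|\leq C_\tau b^{3/2}\e^{\beta/2}=o(1).
\]
Moreover $\Delta f_5=t_1^{-1}(e^{t_1\Delta}f_4-f_4)$ is uniformly $o(1)$. So interior estimates give $\|f_5\|=o(1)$. Also $\|m'v_3\|_-\leq C\sup|v_3|=o(t_1)$.

With $v=v_1+v_2+v_3$ we conclude that $\|y-\Phi'v\|\leq C\tau+o(1)$. Fix $\tau$ so that this is at most $1/4$. Finally, $\sup|v|\leq C_\tau bt_1$ and $\|\Delta v\|\leq C_\tau b$, and the same bounds hold for each $v_j$. Lemma \ref{local} gives $\|v\|_2\leq C_\tau|\log\e|\,b\,\e^{-\beta}\leq\e^{-2\beta}$. It also gives the bound on $\|\cdot\|_0$ used in (\ref{small}). \done

\begin{theorem}\label{main}
If $n\geq 3$, then $X$ contains a sequence of closed connected immersed minimal Lagrangian submanifolds $L_j$ that are Hamiltonian stable and Hamiltonian rigid. Their normalized volume measures, lifted by the tangent planes, converge to the uniform probability measure on the bundle of oriented Lagrangian planes of $X$.
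\end{theorem}
\pf Start with $u_0=0$, and put $u_{k+1}=u_k-v_k$, where $v_k$ is given by proposition \ref{inv} for $y=\Phi(u_k)$. By lemma \ref{nonlin} and induction, $\|u_k\|_2\leq C\e^{n+1/10-2\beta}$ and
\[
\|\Phi(u_{k+1})\|\leq\big(\tfrac14+C\e^{1/10-5\beta}\big)\|\Phi(u_k)\|\leq\tfrac12\|\Phi(u_k)\| .
\]
The limit $u$ solves $F(u)=0$, and it is smooth by elliptic regularity. So $L=L_u$ is a special Legendrian, and its projection to $X$ is a minimal Lagrangian.

As $\delta\to0$, the necks occupy a vanishing fraction of the volume, and $\|u\|_0/\e^2\to0$. Hence the normalized measure of $L$ on $Z$ is within $\e_0+o(1)$ of $\mu$. Moreover $L$ satisfies (\ref{poi}), and it satisfies the first estimate of (\ref{cur}) with $o(1)$ in place of $\e^{n-1}$.

We now determine the low spectrum of $L$. Return to the unscaled metric, and normalize the measure on $L$ so that it approximates the volume of $Y$. By proposition \ref{var} and lemma \ref{spec}, the restrictions of elements of $\kk$ are eigenfunctions of $-\Delta_L$ with eigenvalue $1$. Suppose that for a sequence $\delta\to0$ there is an eigenfunction $v$ with $\|v\|_{L^2}=1$ and eigenvalue $\lambda\leq1$, orthogonal to these restrictions and to the constants.

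Put $\bar v=\sum v_i\zeta_i$, where $v_i$ is the mean of $v$ over $H_i$. If the supports of $\zeta_i$ and $\zeta_j$ meet, then $H_i\cap H_j$ has a definite fraction of the volume of $H_i$. So (\ref{poi}) gives
\[
\|v-\bar v\|_{L^2(L)}\leq C\ell\Lambda,\qquad \|\nabla\bar v\|_{L^2(Y)}\leq C\Lambda,\qquad \|\bar v\|_{L^2(Y)}\leq C .
\]
Let $\cal E$ be the span of the eigenfunctions of $-\frac12\Delta_b$ with eigenvalue at most $\Lambda^3$. Let $h$ be the projection of $\bar v$ to $\cal E$. Then $\|\bar v-h\|_{L^2(Y)}\leq C\Lambda^{-1/2}$.

By subellipticity, elements of $\cal E$ of bounded $L^2$ norm have $C^k$ norms bounded by powers of $\Lambda$. These are powers of $\log(1/\delta)$. So such functions and their derivatives are constant on each $H_i$ up to negligible errors, and their $L^2$ norms on $L$ and on $Y$ are comparable up to such errors. In particular $\|v-h\|_{L^2(L)}=o(1)$.

Let $\psi\in\cal E$ with $\|\psi\|_{L^2}+\|\Delta_b\psi\|_{L^2}\leq C$. Then $\|\nabla^2\psi\|_{L^2}\leq C$ by \cite{FS}. Since $L$ is special, $(\Delta_L\psi+\psi)\,{\rm vol}=\D\psi|_L$. So (\ref{cur}) gives
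\[
0=\int_Lv(\Delta_L\psi+\lambda\psi)=\int_Yh\,(\tfrac12\Delta_b+\lambda)\psi+o(1).
\]
Let $h_+$ be the component of $h$ in the eigenspaces with eigenvalue greater than $1$. The spectrum is discrete, so we may take $\psi=(\frac12\Delta_b+\lambda)^{-1}h_+$. This gives $\|h_+\|_{L^2}=o(1)$.

By lemma \ref{spec}, the rest of $h$ lies in $\mathbb{R}\oplus\kk$. It is also $o(1)$, by (\ref{cur}) and the orthogonality assumed of $v$. Thus $\|v\|_{L^2}=o(1)$, a contradiction.

For small $\delta$, therefore, $0$ is a simple eigenvalue of $-\Delta_L$, there is no eigenvalue in $(0,1)$, and every eigenfunction with eigenvalue $1$ is the restriction of a Killing potential. So $L$ is connected, and by proposition \ref{oh} its projection is Hamiltonian stable and Hamiltonian rigid. Taking $\e_0=1/j$, and then $\delta$ small enough, gives $L_j$. \done

\end{document}
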